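\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\EE{\mathbb{E}}
\def\P{\mathbb{P}}
\def\CC{\mathcal{C}}
\def\DD{\mathcal{E}}
\def\eps{\varepsilon}
\def\les{\lesssim}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\step}[1]{\par\medskip{\sc Step #1}.}

\begin{document}
\title[Near-optimal matchings obey a cubic law]{Near-optimal Euclidean matchings obey a cubic law in dimensions $d\ge4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimensions $d\ge4$, the cheapest way to change a fraction $\delta$ of the pairs in the optimal matching of two random point clouds raises the quadratic cost per point by $\delta^3$, up to logarithms. This is the exponent predicted for matchings by Aldous and Percus. The proof rests on an exact representation of the optimal matching by a weighted uniform spanning tree.
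\end{abstract}

\maketitle

\section{Introduction}

Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent uniform points on the torus $\T=\R^d/L\Z^d$ of volume $L^d=n$, so that locally we see two Poisson processes of unit intensity. A matching is a bijection $T$ from $\{X_i\}$ onto $\{Y_j\}$. Its cost\footnote{For points of $\T$, $y-x$ denotes the shortest vector from $x$ to $y$.} and its distance to a second matching $T'$ are
\[
\CC(T):=\frac1n\sum_{i=1}^n\frac12|T(X_i)-X_i|^2,\qquad D(T,T'):=\frac1n\#\{i\,|\,T(X_i)\ne T'(X_i)\}.
\]
The almost surely unique minimizer $T_*$ is characterized by cyclical monotonicity: no rearrangement of partners along a cycle lowers the cost. We ask for the quantitative form of this property. Writing $\eps(T):=\CC(T)-\CC(T_*)$, we want to determine
\[
\eps_n(\delta):=\min\{\eps(T)\,|\,D(T,T_*)\ge\delta\}
\]
when first $n\uparrow\infty$ and then $\delta\downarrow0$.

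\medskip

A first guess is $\delta^2$. One expects that a fraction $\delta$ of the points can swap partners with a neighbor at a price of order $\delta$ each. It turns out that long cycles do much better.

\begin{theorem}\label{thm:main}
For $d\ge4$ there is a constant $C=C(d)$ such that for every $0<\delta\le\frac1C$
\[
\lim_{n\uparrow\infty}\P\Big(\delta^3\ln^{-C}\tfrac1\delta\ \le\ \eps_n(\delta)\ \le\ \delta^3\ln^{C}\tfrac1\delta\Big)=1.
\]
\end{theorem}

The upper bound comes from a natural competitor. Shift all $Y_j$ by a vector $v$, solve the matching problem again, and call $T_v$ the resulting matching of the original points. Its excess cost is at most $\frac12|v|^2+o(1)$, and we find how many pairs it changes.

\begin{theorem}\label{thm:shift}
For $d\ge4$ there is $C=C(d)$ such that for every $0<|v|\le\frac1C$ and all large $n$
\[
|v|^{\frac23}\ln^{-C}\tfrac1{|v|}\ \le\ \EE D(T_v,T_*)\ \le\ |v|^{\frac23}\ln^{C}\tfrac1{|v|}.
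\]
\end{theorem}

Our motivation has two sources. The first is the study of locally optimal matchings in infinite volume. Huesmann, Mattesini and Otto \cite{HMO} proved that a stationary cyclically monotone Poisson matching cannot exist for $d\le2$. In higher dimensions stationary optimal objects do exist, see Huesmann and Sturm \cite{HuSt} and Holroyd, Janson and W\"astlund \cite{HJW}, and the next question is how firmly optimality determines them. Much is now known about the cost \cite{AKT,AGGT,FeMo,Fe} and about the size and the averages of the displacement \cite{GHO,GKT}. These quantities do not record who is matched to whom.

\medskip

The second source is a program of Aldous and Percus \cite{AP}. For the mean field assignment problem, Aldous \cite{Al} had shown that almost optimal matchings almost coincide with the optimal one. In \cite{AP} it is proposed to classify random optimization problems by the exponent $\alpha$ in $\eps_n(\delta)\approx\delta^\alpha$. On the basis of cavity computations and simulations, $\alpha=3$ is predicted for minimal matching and for the traveling salesman problem, in the mean field as well as in the Euclidean setting; see also \cite{PPR}. Aldous, Bordenave and Lelarge proved $\alpha=2$ for minimal spanning trees \cite{ABL1} and for a one-dimensional dynamic programming problem \cite{ABL2}, where local changes are the cheapest ones. We know of no published proof of an exponent other than $2$.

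\begin{remark}
The Euclidean matching problem in \cite{AP} has one color and uses the length as its cost. We treat two colors and the quadratic cost, which is the setting of \cite{HMO}. We do not remove the logarithms, and we do not prove that $\eps_n(\delta)$ converges.
\end{remark}

\begin{remark}
The main role of the assumption $d\ge4$ is that loop-erased random walk is then diffusive up to logarithms. This fails on $\Z^2$ and $\Z^3$, and we make no claim for $d\le3$.
\end{remark}

Loop-erased walks enter through Lemma \ref{lem:tree}, which identifies the optimal matching with a weighted uniform spanning tree, exactly and for every $n$. As a deterministic object this tree is due to Caracciolo, Sicuro and Sportiello \cite{CSS}, who conjecture that in the plane it is asymptotically uniform. A change of variables to dual potentials that produces a sum over trees was used by Mordant \cite{Mo} in the mean field problem. The exponents of uniform spanning trees in high dimensions are known on regular graphs, see \cite{BJ,Hu,MNS}. Our network is degenerate and has long-range correlations, so we prove what we need directly.

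\subsection{Main steps in the proof of Theorem \ref{thm:main}}

In this outline we ignore logarithms and count everything per unit volume.

\medskip

We add one point $X_0$. This singles out a Kantorovich potential for which each $Y_j$ lies on a face between two Laguerre cells, and these faces form a random spanning tree rooted at $0$, see Lemma \ref{lem:tree}. Any other matching arises from $T_*$ by passing partners along cycles. Passing a partner to the parent in the tree is free. Every other step, which we call a jump, has a price, and $\eps(T)$ is the sum of these prices.

\medskip

The cells have size of order one (Lemma \ref{lem:cell}), which leads to heat kernel bounds for the random walk on them (Lemma \ref{lem:heat}). The key step is the construction of nested subtrees $A_r$ such that
\begin{equation}\label{eq:sk1}
A_r\mbox{ has density }\les\frac1r\mbox{ and is hit by the walk in time }\les r,
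\end{equation}
see Lemma \ref{lem:key}. Jumps of price at most $s$ out of $A_r$ then have density $\les\frac sr$, see Lemma \ref{lem:slack}. This explains the exponent. Cycles of total length $\frac1M$ that follow the tree for $M$ steps at a time need $M^{-2}$ jumps out of $A_M$, and each of them costs $\frac1M$. Allowing for all scales, we obtain
\begin{equation}\label{eq:sk2}
D(T,T_*)\les\frac1M+M^2\eps(T),
\end{equation}
which is the lower bound.

\medskip

For the upper bound we use that the cycles leading from $T_*$ to $T_v$ carry a net flux $|v|$ at a price of only $|v|^2$. A tree path of $j$ steps covers a distance $\les\sqrt j$, see Lemma \ref{lem:good}. Paths much shorter than $M=|v|^{-2/3}$ cannot carry the flux, because a cheap jump is rarely followed soon by another one. Longer paths can carry it only if their total length is at least $\frac1M$. Both this and \eqref{eq:sk2} are contained in Lemma \ref{lem:cycles}.

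\section{Proofs}

Throughout, $d\ge4$ and $n$ is large.\footnote{$C$ denotes a constant that depends only on $d$ and may change from line to line, and $a\les b$ means $a\le Cb$.}

\subsection{The spanning tree}

Let $X_0$ be a further independent uniform point. For $\psi\in\R^{n+1}$ with $\psi_0=0$ we set
\[
\varphi(y):=\min_{0\le k\le n}\Big(\frac12|y-X_k|^2-\psi_k\Big),\qquad s(y,k):=\frac12|y-X_k|^2-\psi_k-\varphi(y)\ge0.
\]
We call $s(y,k)$ the slack, $V_i:=\{s(\cdot,i)=0\}$ the cell of $i$, and $m_i:=|V_i|$ its mass. The lifts of the $X_i$ to $\R^d$ are called sites. The same formulas define the slack of a site and its cell, which is a convex polytope.

The cells define a network on the vertices $0,\dots,n$. It has one edge $e$ between $i\ne j$ for every $(d-1)$-dimensional face $F_e$, modulo periods, between a lift of $X_i$ and a lift of $X_j$. The vector $\xi_e$ between the two sites is normal to $F_e$, and the conductance is
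\[
c_e:=\frac{|F_e|}{|\xi_e|}.
\]
We use two standard facts of semi-discrete transport, see \cite{KMT} and, for the periodic case, \cite{BPR}. The map $\psi\mapsto m$ is a $C^1$ bijection from $\{\psi\,|\,\mbox{all }m_i>0\}$ onto the simplex $\{m_i>0,\sum m_i=n\}$. Its derivative is the Laplacian of the network, that is, $\partial m_i/\partial\psi_j=-\sum_{e=ij}c_e$ for $i\ne j$.

\begin{lemma}\label{lem:tree}
Almost surely there are a unique $\psi$ and a unique tree on $\{0,\dots,n\}$ with labeled edges $a_1b_1,\dots,a_nb_n$ such that $Y_j\in V_{a_j}\cap V_{b_j}$ for all $j$. Moreover:
\begin{itemize}
\item[(i)] For $i\ne0$, $T_*(X_i)$ is the point on the edge that leads from $i$ towards $0$.
\item[(ii)] The vector $m$ is uniform on the simplex and independent of $X$.
\item[(iii)] Given $(X,m)$, the faces containing the $Y_j$ form a spanning tree of the network, chosen with probability proportional to $\prod c_e$. Given this tree, the points on its faces are independent and uniform.
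\end{itemize}
\end{lemma}

\begin{proof}
{\sc Step 1}. Existence and uniqueness, cf.~\cite{CSS}. Take an extremal optimal coupling of $\frac n{n+1}\sum_i\delta_{X_i}$ and $\sum_j\delta_{Y_j}$. Its support is a forest. A component with $a$ of the $X$'s and $b$ of the $Y$'s satisfies $an=b(n+1)$, so there is only one component, with $2n$ edges. Each $Y_j$ has degree at least two because $1>\frac n{n+1}$, hence exactly two. An optimal dual solution provides $\psi$.

Conversely, let $\psi$ and a labeled tree be as in the statement. For a vertex $k$, match every $Y_j$ to that endpoint of its edge which is further from $k$. This matching has zero slack, so it is the almost surely unique optimal matching of $\{X_i\}_{i\ne k}$. These $n+1$ matchings determine the labeled tree, and $k=0$ gives (i). The tree determines $\psi$ through
\begin{equation}\label{eq:psi}
\psi_{a_j}-\psi_{b_j}=\frac12|Y_j-X_{a_j}|^2-\frac12|Y_j-X_{b_j}|^2,\qquad j=1,\dots,n.
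\end{equation}

\step2 Change of variables. Fix $X$ and a labeled tree. The right-hand side of \eqref{eq:psi} is a piecewise affine function of $Y_j$. Its gradient is the vector between the two nearest lifts and does not vanish. The left-hand sides form a linear function of $(\psi_1,\dots,\psi_n)$ with determinant $\pm1$. By the coarea formula, on the event that this tree occurs and all $m_i>0$, the law of $(\psi,Y)$ is
\[
n^{-n}\,d\psi\ \prod_{j=1}^n\ \sum_{e=a_jb_j}\frac1{|\xi_e|}\mathcal H^{d-1}|_{F_e}(dY_j).
\]
We integrate out $Y$ and sum over all trees and their $n!$ labelings. By the matrix-tree theorem the result is $n!\,n^{-n}\det(\partial m_i/\partial\psi_j)_{i,j\ge1}\,d\psi=n!\,n^{-n}dm_1\cdots dm_n$. This is the uniform distribution on the simplex and has mass one. Hence all $m_i$ are almost surely positive, and (ii) and (iii) follow.
\end{proof}

We call $(X,m)$ the environment. By (ii), $\P(m_i<a)\le a$, and we may write $m_i=nE_i/\sum_jE_j$ with independent standard exponentials $E_i$.

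We orient the tree towards $0$. The future of a vertex $x$ is the path from $x$ to $0$, including $x$. The past of $x$ is the set of vertices whose future contains $x$.

\subsection{The $L^\infty$-estimate}

On $\R^d$, the function $u:=\frac12|y|^2-\varphi$ is convex, and $\nabla u$ sends each cell to its site. We set $z:=\nabla\varphi=y-\nabla u$ and
\[
\rho_i:=2+\operatorname{ess\,sup}\{|z(y)|\ |\ {\rm dist}(y,V_i)\le1\}.
\]
If a site $x$ has slack $s$ at $y$, then $u(y+e)-u(y)\ge e\cdot x-s$ for all unit vectors $e$. The left-hand side is at most $e\cdot y+\frac12+\sup_{B_1(y)}|z|$. Therefore
\begin{equation}\label{eq:site}
\mbox{a site with slack $s$ at a point of $V_i$ is within distance $\rho_i+s-1$ of that point.}
\end{equation}

The next lemma is a large-scale regularity estimate of the type obtained in \cite{GHO,GKT}. We need it for random masses and uniformly in $n$. We prove it by compactness, in the manner of \cite{AL}.

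\begin{lemma}\label{lem:cell}
For all $t>0$ we have $\EE\#\{i\,|\,\rho_i>t\}\les ne^{-t^d/C}$.
\end{lemma}

\begin{proof}
{\sc Step 1}. A deterministic statement. We claim that there are finitely many fields $f_1,\dots,f_N\in C_c^\infty(\R^d;\R^d)$ with the following property. Let $u$ be any convex function such that $\frac12|y|^2-u$ is periodic for some cubic lattice. Let $z=y-\nabla u$ and $W:=\nabla\Delta^{-1}((\nabla u)_\#dy-1)$. Suppose that
\begin{equation}\label{eq:growth}
|z(y)|\le2(1+|y|)^{\frac14}\ \mbox{a.e.},\qquad|p-y_0|\ge1\ \mbox{for some }|y_0|\le\tfrac1N,\ p\in\partial u(y_0).
\end{equation}
Then $|\int W\cdot f_j|>1$ for some $j\le N$.

Let $\chi_b$ be a standard mollifier at scale $b\in\mathbb N$. Let $f_1,f_2,\dots$ list all integer multiples of the fields $\chi_be_\alpha$ and $\nabla\zeta$, where $\zeta$ runs through a countable dense subset of $C_c^\infty$. If the claim fails for every $N$, we obtain a sequence $u_N$ with $\int W_N\cdot f_j\to0$ for all $j$. By \eqref{eq:growth}, after subtracting constants and passing to a subsequence, $u_N\to u$ locally uniformly and $\nabla u_N\to\nabla u$ a.e., and $(\nabla u)_\#dy=dy$.

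Almost every point belongs to at most one subdifferential of $u$. Thus $|\partial u(B)|=|(\nabla u)^{-1}(\partial u(B))|=|B|$ for Borel sets $B$, so $u$ is an entire Alexandrov solution of $\det\nabla^2u=1$, and hence a viscosity solution. By the theorem of J\"orgens, Calabi and Pogorelov in the form of \cite[Theorem 1.1]{CL}, every such function is a quadratic polynomial. By \eqref{eq:growth}, the limit of $z_N$ is therefore a constant $\bar z$ with $|\bar z|\ge1$.

Now let $\zeta$ be periodic with $\Delta\zeta$ equal to the periodization of $\partial_\alpha\chi_b$. Since $z_N$ and $W_N$ are gradients of periodic functions,
\[
\int_{\R^d}\chi_b\,e_\alpha\cdot(z_N-W_N)=\int_{\rm period}\big(\zeta(y-z_N)-\zeta(y)+\nabla\zeta(y)\cdot z_N\big)\,dy.
\]
The Hessian $\nabla^2\zeta$ is the periodization of $\nabla^2\partial_\alpha\Delta^{-1}\chi_b=O((b+|y|)^{-d-1})$. By Taylor's formula and \eqref{eq:growth}, the modulus of the right-hand side is
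\[
\les\int_{\R^d}(b+|y|)^{-d-1}(1+|y|)^{\frac12}dy\les b^{-\frac12}.
\]
In the limit we get $|\bar z|\les b^{-1/2}$ for every $b$, a contradiction.

\step2 Choice of a center and a scale. We return to the random $u$. Let $\lambda(a)$ be the smallest $\lambda$ such that $|z(y)|\le\lambda^{3/4}(\lambda+|y-a|)^{1/4}$ for a.e.~$y\in\R^d$. We claim that
\begin{equation}\label{eq:lambda}
\P(\lambda(a)>t)\les e^{-t^d/C}.
\end{equation}
Let $a=0$ and $\lambda=\lambda(0)>t\gg1$. Since $|z|\les L$, minimality yields $y_0$ and $p\in\partial u(y_0)$ with $|p-y_0|=\lambda_0:=\lambda^{3/4}(\lambda+|y_0|)^{1/4}$. We have $t\le\lambda_0\les L$, $|y_0|\le\lambda_0^4$ and $\lambda_0\le\lambda+|y_0|$. The last inequality gives
\[
|z(y)|\le\lambda_0\Big(1+\frac{|y-y_0|}{\lambda_0}\Big)^{\frac14}.
\]
Let $k=\lfloor\lambda_0\rfloor$ and let $\bar y\in\Z^d$ be closest to $y_0$. Then $\frac1kz(\bar y+k\,\cdot)$ satisfies \eqref{eq:growth}, so for some $j\le N$
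\begin{equation}\label{eq:data}
\Big|\int\frac1kW(\bar y+ky)\cdot f_j(y)\,dy\Big|>1.
\end{equation}

Fix $k\les L$, $\bar y$ and $j$. The integral in \eqref{eq:data} equals $\sum_im_ig(X_i)$ for a deterministic $g$ of mean zero. The Green function of $\T$ has gradient $O(|x|^{1-d})$, so $|g(x)|\les k^{-d}(1+|x-\bar y|/k)^{1-d}$. As $d\ge3$, this gives $\sup|g|+\int g^2\les k^{-d}$. We apply Bernstein's inequality to $\sum_iE_ig(X_i)$ and use $\P(\sum_iE_i<\frac n2)\le e^{-n/C}$. It follows that \eqref{eq:data} has probability $\les e^{-k^d/C}$. Summing over $j$, over $|\bar y|\les k^4$ and over $k\ge t-1$ proves \eqref{eq:lambda}.

\step3 Conclusion. On the cell of $X_i$ we have $z(y)=y-X_i$. If $|a-X_i|\le1$, this cell therefore lies within distance $C(1+\lambda(a))$ of $a$, and so $\rho_i\les1+\lambda(a)$. The lemma follows from \eqref{eq:lambda} by integrating over $a$ and using the Cauchy--Schwarz inequality.
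\end{proof}

\subsection{The heat kernel estimate}

Let $r$ be dyadic with $4\le r\le n^{0.49}$ and put $\ell:=\ln^2r$. In this subsection and the next, $K$ stands for a quantity of the form $C\ln^Cr$ that may change from line to line. A vertex $i$ is $r$-regular if
\[
\rho_i\le\ell,\qquad m_i\ge e^{-\ell},\qquad\#\{j\,|\,|X_j-X_i|\le1\}\le\ell.
\]
By Lemmas \ref{lem:tree} and \ref{lem:cell},
\begin{equation}\label{eq:irreg}
\EE\#\{r\mbox{-irregular vertices}\}\les ne^{-\ell/C}.
\end{equation}
We consider the walk that leaves $i$ along the edge $e$ at rate $c_e/\mu_i$, where
\[
\mu_i:=m_i+w_i,\qquad w_i:=\sum_{e\ni i}c_e|\xi_e|^2.
\]
We write $\|f\|^2:=\sum_i\mu_if_i^2$ and $\DD(f):=\sum_{e=ij}c_e(f_i-f_j)^2$. At a regular vertex, $|\xi_e|\le2\ell$ by \eqref{eq:site}, and $\mu_i\le K$ because the cell is convex. A ball of radius $b\ge1$ contains $\les\ell b^d$ regular points.

Let the walk be killed at the time $\tau$ when it enters a set $A$. We denote by $p_t$ its heat kernel with respect to $\mu$, and by $S_t\in\R^d$ the sum of the vectors $\xi_e$ traversed up to time $t\wedge\tau$. We set
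\[
G:=\int_0^\infty p_t\,dt,\quad h(x):=\EE_x\tau=\sum_i\mu_iG(x,i),\quad H:=\max h,\quad J(x):=\sum_i\mu_iG(x,i)^2.
\]

\begin{lemma}\label{lem:heat}
We have $\sum_i\mu_i\les n$. If $A$ contains $0$ and all $r$-irregular vertices, then for $x,x'\notin A$
\begin{align}
&\P_x\Big(\sup_{t'\le t}|S_{t'}|>a\ell\sqrt t\Big)\les e^{-a/C}\qquad\mbox{for }a,t\ge1,\label{eq:disp}\\
&p_t(x,x')\les t^{-2}+n^{-1}\qquad\mbox{for }t\ge t_0:=C\ell^3,\label{eq:heat}\\
&G(x,x)\le\frac K{\mu_x}+C\frac Hn,\qquad J(x)\le KG(x,x)+C\ln(2+H)+C\frac{H^2}n.\label{eq:bubble}
\end{align}
In particular, for $a\ge1$,
\begin{equation}\label{eq:range}
\P_x(\mbox{more than $Ka^d$ vertices are visited up to time }1)\les e^{-a/C}.
\end{equation}
\end{lemma}

\begin{proof}
{\sc Step 1}. Displacement. The outer normal of a cell integrates to zero, that is, $\sum_{e\ni i}c_e\xi_e=0$ with $\xi_e$ pointing away from $i$. Hence $S$ is a martingale. Its jumps are at most $2\ell$, and its predictable quadratic variation grows at rate $w_i/\mu_i\le1$. The exponential maximal inequality with parameter $(\ell\sqrt t)^{-1}$ gives \eqref{eq:disp}, and \eqref{eq:range} follows.

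\step2 A trace inequality. We view $f$ as the function on $\T$ that equals $f_i$ on $V_i$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:TV}
\int|\nabla f^2|=\sum_{e=ij}|F_e||f_i^2-f_j^2|\les\DD(f)^{\frac12}\|f\|.
\end{equation}
Let $a_{i,e}$ be the signed distance from the site $X_i$ to the hyperplane of $F_e$, so that $a_{i,e}+a_{j,e}=|\xi_e|$. The divergence theorem for $y-X_i$ gives $d\,m_i\ge\sum_{e\ni i}|F_e|a_{i,e}$, where we dropped the positive contribution of faces between two lifts of $X_i$. Multiplying by $f_i^2$ and summing, we find
\[
d\int f^2\ge\frac12\sum_iw_if_i^2+\frac12\sum_{e=ij}|F_e|(a_{i,e}-a_{j,e})(f_i^2-f_j^2).
\]
The choice $f=1$ shows $\sum_iw_i\le2dn$. If $i$ or $j$ is regular, then $|a_{i,e}|,|a_{j,e}|\le\ell$ by \eqref{eq:site}. Hence
\begin{equation}\label{eq:trace}
\|f\|^2\les\int f^2+\ell\int|\nabla f^2|\qquad\mbox{if $f$ vanishes on the irregular vertices.}
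\end{equation}

\step3 Nash's argument. Let $\ell\le b\le L$. We tile $\T$ by cubes of side comparable to $b$ and apply on each of them the $L^1$ Poincar\'e inequality to $f^2$ minus its median. This gives $\int f^2\les b\int|\nabla f^2|+b^{-d}(\int|f|)^2$. With \eqref{eq:TV} and \eqref{eq:trace} we obtain
\[
\|f\|^2\les b^2\DD(f)+b^{-d}\Big(\sum_i\mu_i|f_i|\Big)^2.
\]
Thus $g(t):=\|p_t(x,\cdot)\|^2=p_{2t}(x,x)$ satisfies $g'\le-g/(Cb^2)$ as long as $g\ge Cb^{-d}$. We start from $g(0)\le e^\ell$ and use $b=\ell,2\ell,4\ell,\dots$ in turn. It follows that $g\les b^{-d}$ from time $C\ell^3+Cb^2$ on. Since $d\ge4$ and $p_t(x,x')^2\le p_t(x,x)p_t(x',x')$, this proves \eqref{eq:heat}.

By the Markov property $\P_x(\tau>t)\le2e^{-t/(CH)}$. After doubling $t_0$ we may therefore insert a factor $e^{-t/(CH)}$ into \eqref{eq:heat}. Now \eqref{eq:bubble} follows from $p_t(x,x)\le1/\mu_x$ and $J(x)=\int_0^\infty tp_t(x,x)dt$ by splitting the integrals at $t_0$.
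\end{proof}

\subsection{Key step: Thin subtrees that are hit quickly}

By Lemma \ref{lem:tree} (iii), we can generate the tree by Wilson's algorithm \cite{Wi}, \cite[Section 4.1]{LP}, which we use in the following form. Suppose that the futures of some vertices have been revealed, each vertex being chosen on the basis of the environment, of what has been seen before, and of independent randomness. Let $A$ be the union of these futures and $\{0\}$. Then the future of a further vertex $x$, up to its entrance into $A$, is distributed as the loop erasure of the walk from $x$ killed on $A$. We attach to each step of the walk an independent uniform point of the face that is crossed. The steps that survive the erasure then carry the points $T_*(X_i)$.

We also use a result of Lyons, Peres and Schramm \cite[Lemma 1.2 and Remark 1.3]{LPS}. For two independent copies of a killed Markov chain with arbitrary starting points, the probability that the second meets the loop erasure of the first is at least $2^{-8}$ times the probability that it meets the first. This suggests the quantity
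\[
I_A(x):=\sum_{x'}\mu_{x'}\P(\mbox{independent walks from $x,x'$, killed on $A$, share a vertex outside }A),
\]
which decreases as $A$ grows.

Let $\bar r$ be the largest dyadic number below $n^{0.49}$, and $A_{2\bar r}:=\{0\}$. We define $A_r\supset A_{2r}$ for $r=\bar r,\frac{\bar r}2,\dots,4$ in two stages.
\begin{itemize}
\item Let $\Pi_r$ be a Poisson process on the vertices with intensity $\mu/r^2$. Given the environment, these processes are independent of each other and of $Y$. Let $A_r'$ be the union of $A_{2r}$ and the futures of the points of $\Pi_r$ and of the $r$-irregular vertices.
\item Let $\Xi_r:=\{x\,|\,I_{A_r'}(x)>2^9\ell r^2\}$. Let $A_r$ be the union of $A_r'$ and the futures of the points of $\Xi_r$.
\end{itemize}
Conditioning on $A_r$ or $A_r'$ will always mean conditioning on everything revealed up to that stage.

\begin{lemma}\label{lem:key}
The following holds for dyadic $4\le r\le\bar r$.
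\begin{itemize}
\item[(i)] The walk killed on $A_r$ satisfies $H\le Kr$.
\item[(ii)] If $r<\bar r$, the expected number of vertices of $A_r\setminus A_{2r}$ that are not in the future of a point of $\Pi_r$ is $\les ne^{-\ell/C}$.
\item[(iii)] $\EE\#A_r\le Kn/r+o(n)$.
\end{itemize}
\end{lemma}

\begin{proof}
{\sc Step 1}. Few intersections force a short lifetime. We prove (i). By construction $I_{A_r}\le2^9\ell r^2$ everywhere. We may assume $H\ge8t_0$, and we pick $x$ with $h(x)=H$.

Call $i$ light if $\mu_i<1/K_1$, and heavy otherwise. By \eqref{eq:disp}, with probability at least $\frac78$ the walk is at time $t_0$ either dead or in a given set of at most $K$ vertices. By \eqref{eq:heat}, each light vertex is occupied at that time with probability $\les1/K_1$. We choose $K_1=C\ln^Cr$ so that, from any starting point, the walk is alive at a light vertex at time $t_0$ with probability at most $\frac14$. By the Markov property, the expected time spent at light vertices is then at most $t_0+\frac H4$.

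For independent walks from $x$ and $x'$ with occupation times $t_i$ and $t_i'$, let $\Lambda_{x'}:=\sum_{i\ \rm heavy}t_it_i'/\mu_i$. Since $\sum_i\mu_iG(x,i)h(i)=\frac12\EE_x\tau^2\ge\frac12H^2$, we have
\[
\sum_{x'}\mu_{x'}\EE\Lambda_{x'}=\sum_{i\ \rm heavy}\mu_iG(x,i)h(i)\ge\frac{H^2}2-H\Big(t_0+\frac H4\Big)\ge\frac{H^2}8.
\]
Since $\EE_xt_it_j=\mu_i\mu_j(G(x,i)+G(x,j))G(i,j)$, we have
\begin{align*}
\sum_{x'}\mu_{x'}\EE\Lambda_{x'}^2&=\sum_{i,j\ \rm heavy}\mu_i\mu_j\big(G(x,i)+G(x,j)\big)\big(h(i)+h(j)\big)G(i,j)^2\\
&\le4H^2\max_{i\ \rm heavy}J(i).
\end{align*}
The Cauchy--Schwarz inequality and \eqref{eq:bubble} yield
\[
H^2\les I_{A_r}(x)\max_{i\ \rm heavy}J(i)\le Kr^2\Big(\ln(2+H)+\frac{H^2}n\Big).
\]
As $Kr^2\le\frac n2$, the last term can be absorbed, and (i) follows.

\step2 Many intersections are rare. We claim that
\begin{equation}\label{eq:Xi}
\P(x\in\Xi_r)\le2e^{-\ell}.
\end{equation}
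Let $U$ be the $\mu$-mass of the vertices whose future meets that of $x$ outside $A_r'$. It is the mass of the past of the last vertex outside $A_r'$ in the future of $x$, and zero if there is none. Suppose $U>a$. Then the first vertex in the future of $x$ whose past has mass larger than $a$ lies outside $A_r'$, so its past contains no point of $\Pi_r$. This vertex is determined by the tree alone. Therefore $\P(U>a)\le e^{-a/r^2}$, and $\EE e^{U/(2r^2)}\le2$.

On the other hand, Wilson's algorithm and \cite{LPS} give $\EE[U\,|\,A_r']\ge2^{-8}I_{A_r'}(x)$. Jensen's and Markov's inequalities now imply \eqref{eq:Xi}.

\step3 One scale. Let $r<\bar r$. By (i) for $2r$, by \eqref{eq:range}, and by the Markov property at integer times, a walk killed on a superset of $A_{2r}$ visits at most $Kr$ vertices on average. Together with \eqref{eq:irreg} and \eqref{eq:Xi} this proves (ii). Since $\EE\#\Pi_r\les n/r^2$, it also gives $\EE\#(A_r\setminus A_{2r})\le Kn/r$. Summing over the scales reduces (iii) to $\EE\#A_{\bar r}=o(n)$.

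\step4 The top scale. Let $r=\bar r$. With probability $1-o(1)$ there is no irregular vertex, $m_0\ge\frac1n$, and fewer than $\frac12n^{0.95}$ cells have $m_i<n^{-0.06}$. We fix such an environment.

If $f$ vanishes on a set $A$ of total mass $m(A)$, the $L^1$ Poincar\'e inequality on $\T$ gives $\int f^2\les L\frac n{m(A)}\int|\nabla f^2|$. By \eqref{eq:TV}, \eqref{eq:trace} and $L^2\le n^{1/2}$, we get $\|f\|^2\les n^{5/2}m(A)^{-2}\DD(f)$. From any starting point, the walk therefore avoids $A$ for a time $t$ with probability at most
\[
e^K\exp\Big(-\frac{t\,m(A)^2}{Cn^{5/2}}\Big).
\]
We apply this to $A=\{0\}$, and to sets of $\lceil n^{0.95}\rceil$ vertices, for which $m(A)\ge\frac12n^{0.89}$.

Run the walk until it hits $0$, and divide time into windows of length $n^{0.8}$. Outside an event of probability $\frac1n$ the following holds. The walk dies before time $n^5$. It visits at most $Kn^{0.8}$ vertices per window, by \eqref{eq:range}. If at the start of a window its loop erasure has at least $\lceil n^{0.95}\rceil$ vertices, then during this window it dies or returns to one of the first $\lceil n^{0.95}\rceil$ of them. Consequently the loop erasure never has more than $2n^{0.95}$ vertices. Finally, $\Pi_{\bar r}$ has $\les n^{0.02}$ points on average, and $\Xi_{\bar r}$ is empty with probability $1-o(1)$ by \eqref{eq:Xi}. Thus $\EE\#A_{\bar r}=o(n)$.
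\end{proof}

\subsection{Trading distance against length}

From now on $M\gg1$ is dyadic and does not depend on $n$. We put $R:=M^{10}$ and let $r_0$ be the largest dyadic number below $M^{1/(4d+4)}$. The letter $K$ now stands for $C\ln^CM$, we set $\ell:=\ln^2R$, and regular means $R$-regular. All vertices outside $A_R$ are regular. We write
\[
\av{Z}:=\limsup_{n\uparrow\infty}\frac1n\EE Z.
\]
For $r\ge r_0$, the bound in Lemma \ref{lem:key} (ii) is at most $nM^{-10}$.

A vertex $x$ with future $x_0,x_1,\dots$ is called good if
\begin{itemize}
\item[(G1)] $|X_x-X_i|>1$ for all $i\in A_R$;
\item[(G2)] for all dyadic $r_0\le r\le M$, its future has at most $Kr$ vertices outside $A_r$;
\item[(G3)] whenever $x_0,\dots,x_j$ all satisfy (G1), the sum of the vectors $\xi_e$ from $x_0$ to $x_j$ has norm at most $K\sqrt j$.
\end{itemize}
Otherwise it is called bad.

\begin{lemma}\label{lem:good}
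For a suitable choice of $K$ in this definition, $\av{\#\{\mbox{bad vertices}\}}\le KM^{-10}$.
\end{lemma}

\begin{proof}
At most $K\#A_R$ vertices violate (G1), which is enough by Lemma \ref{lem:key} (iii). By Lemma \ref{lem:key} (i) and \eqref{eq:range}, outside an event of probability $M^{-10}$ the walk killed on $A_r$ lives for a time at most $Kr$ and visits at most $K$ vertices per unit of time. This settles (G2).

For (G3) we condition on $A_R$ and run the walk from $x$, killed on $A_R$. By $H\le KR$ and \eqref{eq:disp} for dyadic $t\le R^2$,
\begin{equation}\label{eq:slow}
\P_x\big(|S_t|\le K\sqrt{1+t}\mbox{ for all $t$, and }\tau\le R^2\big)\ge1-M^{-10}.
\end{equation}
We have to show that the erased loops do not take up much more time than the number of remaining steps.

Let $G_a$ be the Green function with killing on $A_R\cup\{x_0,\dots,x_{a-1}\}$. Given its loop erasure, the walk is recovered by inserting at each $x_a$ an independent walk with this killing, stopped when it leaves $x_a$ for the last time \cite[Section 9.5]{LL}. The expected time that this piece spends at $k$ is
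\[
\mu_k\frac{G_a(x_a,k)^2}{G_a(x_a,x_a)}=\mu_k(G_a-G_{a+1})(k,k).
\]
The sum over $a\le j$ is $\mu_k(G-G_{j+1})(k,k)$. This is the expected time that a walk from $k$ spends at $k$ after hitting $\{x_0,\dots,x_j\}$, so it is at most $\sum_{a\le j}\mu_kG(x_a,k)^2/G(x_a,x_a)$. We sum over $k$ and use \eqref{eq:bubble}. The conditional expectation of the time of the last exit from $x_j$ is thus at most
\[
\sum_{a\le j}\frac{J(x_a)}{G(x_a,x_a)}\le K\sum_{a\le j}\Big(1+\frac1{G(x_a,x_a)}\Big).
\]
If $x_a$ satisfies (G1), then $f_i:=(1-|X_i-X_{x_a}|)_+$ vanishes on $A_R$. Dirichlet's principle gives $1/G(x_a,x_a)\le\DD(f)\le\sum_{f_i>0}w_i\le K$.

Now suppose that the loop erasure violates (G3), with a much larger $K$, at some index $j\ge1$. With conditional probability at least $\frac12$, the walk is at $x_j$ before time $Kj$. Then the event in \eqref{eq:slow} fails, since on that event no erased loop winds around $\T$. Hence (G3) fails with probability at most $2M^{-10}$.
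\end{proof}

\subsection{The slack estimate}

An $s$-exit of a vertex $i\ne0$ is a vertex $k$, different from $i$ and from its parent, with $s(T_*(X_i),k)\le s$. We call $i$ $s$-cheap if it has an $s$-exit.

The class $r(i)$ of a vertex $i\notin A_M$ is the smallest dyadic $r\ge r_0$ with $i\notin A_r$. We let $P_r(s)$ be the set of vertices $i$ of class $r$ that have a good $s$-exit whose future contains an $s$-cheap vertex $i'\ne i$ outside $A_r$.

\begin{lemma}\label{lem:slack}
For $M^{-2}\le s\le M^{-1}$ and dyadic $r_0\le r\le M$,
\begin{align}
\av{\#\{i\ s\mbox{-cheap}\}}&\le Ks^{\frac34},\label{eq:c0}\\
\av{\#\{i\in A_r\ s\mbox{-cheap}\}}&\le K\frac sr,\label{eq:c1}\\
\av{\#P_r(s)}&\le K\frac sr(rs)^{\frac14}.\label{eq:c2}
\end{align}
\end{lemma}

\begin{proof}
{\sc Step 1}. Cheap steps. A step of the walk from $i$ to $j$ with attached point $y$ is called cheap if $s(y,k)\le s$ for some $k\ne i,j$. For regular $i$ let $\nu_i/\mu_i$ be the rate of cheap steps out of $i$, and put $\nu_i=0$ otherwise. A walk from $x$ makes $G(x,i)\nu_i$ cheap steps out of $i$ on average.

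By \eqref{eq:site}, only points $X_j,X_k$ within distance $2\ell$ of $X_i$ matter. On the face between $i$ and $j$, the slack of the site $X_k$ is nonnegative and affine, with gradient the tangential part of $X_i-X_k$. So it is at most $s$ only in a slab of width $s|X_j-X_i|/|(X_j-X_i)\wedge(X_k-X_i)|$. Hence
\[
\nu_i\le Ks\kappa_i,\qquad\kappa_i:=\sum_{j,k}\frac1{|(X_j-X_i)\wedge(X_k-X_i)|},
\]
where the sum runs over distinct $j,k\ne i$ with $X_j,X_k\in B_{2\ell}(X_i)$. Since $d-1>2$, the function $|\xi\wedge\xi'|^{-2}$ is locally integrable, and so $\EE\kappa_i^2\le K$. In particular,
\begin{equation}\label{eq:nu}
\Big\langle\sum_i\nu_i^2\Big\rangle\le Ks^2,\qquad\Big\langle\sum_i\nu_i\Big\rangle\le Ks.
\end{equation}

\step2 Proof of \eqref{eq:c1}. For $r\le r'<R$ we condition on $A_{2r'}$ and kill the walk there. The expected number of cheap vertices outside $A_{2r'}$ in the futures of $\Pi_{r'}$ is at most
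\[
\frac1{r'^2}\sum_{x,i}\mu_xG(x,i)\nu_i=\frac1{r'^2}\sum_ih(i)\nu_i\le\frac K{r'}\sum_i\nu_i.
\]
We sum over $r'$ and use \eqref{eq:nu}. By Lemma \ref{lem:key} (ii) and (iii), the remaining vertices of $A_r$ contribute at most $KM^{-10}$.

\step3 Proof of \eqref{eq:c2} for $r>r_0$. We condition on $A_r$ and kill the walk there. Let $q_k$ be the probability that the walk from $k$ makes a cheap step. Write $k\sim i$ if $i,k\notin A_r$ and $|X_i-X_k|\le2\ell$. Each vertex has at most $K$ such neighbors.

Since $P_r(s)\subset A_{r/2}\setminus A_r$, Lemma \ref{lem:key} (ii) allows us to count only those $i$ that lie in the future of some $x\in\Pi_{r/2}$. For fixed $x$, $i$ and exit $k\sim i$, run Wilson's algorithm first from $x$ and then from $k$. The first walk has to make a cheap step out of $i$. In addition, either the second walk makes a cheap step or the first walk makes another one.

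The former alternative has probability at most $G(x,i)\nu_iq_k$. For the latter, let $N$ be the number of cheap steps of the first walk. The sum of its probabilities over $i$ and $k$ is at most $K\EE[N1_{N\ge2}]\le2K\EE(N-1)_+$. Now $(N-1)_+$ counts the cheap steps that are followed by a further one. By the Markov property, its expectation is at most $\sum_iG(x,i)\nu_i\sum_{k\sim i}q_k$. We integrate over $x$ against the intensity $4\mu/r^2$ and use $H\le Kr$. The expected count is at most
\begin{equation}\label{eq:pair}
\frac Kr\sum_{k\sim i}\nu_iq_k\le\frac Kr\Big(\sum_i\nu_i^2\Big)^{\frac12}\Big(\sum_kq_k\Big)^{\frac12}.
\end{equation}
As in Step 2, $\sum_k\mu_kq_k\le Kr\sum_i\nu_i$. Separating the vertices with $m_k<a$ gives $\av{\sum_kq_k}\le a+Krs/a$. We choose $a=\sqrt{rs}$ and conclude by \eqref{eq:nu} and \eqref{eq:pair}.

\step4 The smallest scale. We condition on $A_R$ and kill the walk there. By \eqref{eq:bubble}, $G(i,i)\le K/m_i$. From any starting point, a cheap step out of $i$ thus occurs with probability at most
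\[
\min\{1,G(i,i)\nu_i\}\le\pi_i:=\Big(\frac{Ks\kappa_i}{m_i}\Big)^{\frac34}.
\]
Hence $i\notin A_R$ is cheap with probability at most $\pi_i$. Since $m$ is independent of $X$, we have $\EE\pi_i\le Ks^{3/4}$, which gives \eqref{eq:c0}.

Two distinct vertices $i,i'\notin A_R$ are both cheap with probability at most $3\pi_i\pi_{i'}$. Indeed, run Wilson's algorithm from $i$ and then from $i'$. Either the first walk makes both cheap steps, in one of two orders, or each walk makes one. For $i\in P_{r_0}(s)$, property (G2) of the exit gives $|X_i-X_{i'}|\le Kr_0$. We use $\EE(m_im_{i'})^{-3/4}\les1$, the bound $(\kappa_i\kappa_{i'})^{3/4}\le\kappa_i^{3/2}+\kappa_{i'}^{3/2}$, and H\"older's inequality to obtain
\[
\av{\#P_{r_0}(s)}\le Kr_0^ds^{\frac32}.
\]
Since $r_0^{d+1}s^{1/4}\le1$, this is \eqref{eq:c2} for $r=r_0$.
\end{proof}

\subsection{Cutting the cycles}

We denote the mean displacement of a matching by $\Phi(T):=\frac1n\sum_{i=1}^n(T(X_i)-X_i)$.

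\begin{lemma}\label{lem:cycles}
Let $M^{-1/2}\le\theta\le1$. For large $n$, with probability at least $\frac34$, every matching $T$ satisfies, with $D=D(T,T_*)$ and $\eps=\eps(T)$,
\begin{align}
D&\le K\big(M^{-1}+M^2\eps\big),\label{eq:length}\\
|\Phi(T)-\Phi(T_*)|&\le K\Big(\sqrt{D(M^{-2}+M\eps)}+\theta^{-1}M^{\frac32}\eps+\theta^{\frac54}M^{-\frac32}\Big).\label{eq:flux}
\end{align}
Here $K$ does not depend on $\theta$.
\end{lemma}

\begin{proof}
We shall use $\les\ln M$ of the expectation bounds from Lemmas \ref{lem:key}, \ref{lem:good} and \ref{lem:slack}, together with $\av{\sum_i\rho_i1_{\rho_i>\ell}}\le M^{-10}$ from Lemma \ref{lem:cell}. None of them involves $T$. By Markov's inequality, with probability at least $\frac34$ they all hold for the given realization, at the expense of another factor $K$. We fix such a realization.

\step1 Jumps. Define the permutation $\sigma$ of $\{1,\dots,n\}$ by $T(X_{\sigma(i)})=T_*(X_i)$. It moves $nD$ vertices. We call $s_i:=s(T_*(X_i),\sigma(i))$ the price of $i$. Since $T_*$ has zero slack and the potentials cancel,
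\begin{equation}\label{eq:price}
\sum_is_i=n\eps.
\end{equation}
A vertex $i$ is a jump if $\sigma(i)$ is neither $i$ nor its parent. In that case $\sigma(i)$ is an $s_i$-exit. Every nontrivial cycle of $\sigma$ contains a jump, because the tree has no cycles.

\step2 Proof of \eqref{eq:length}. We cut the cycles after each jump. The pieces are oriented paths in the tree. A piece that ends in a jump of class $r$ avoids $A_r$. By (G2) for its first good vertex, it has at most $Kr$ good vertices. In the same way, a piece that ends in $A_M$ has at most $KM$ good vertices outside $A_M$. Setting, in this step only, $r(i):=M$ on $A_M$, we obtain
\[
nD\le\#A_M+\#\{\mbox{bad vertices}\}+K\sum_{i\ \rm jump}r(i).
\]
The first two terms are at most $Kn/M$. By \eqref{eq:price}, the jumps with $s_i>r(i)/M^2$ contribute at most $nM^2\eps$ to the sum. The other jumps are $r(i)/M^2$-cheap. By \eqref{eq:c1}, those with $r(i)=r>r_0$ contribute at most $Knr/M^2$. By \eqref{eq:c0}, those with $r(i)=r_0$ contribute at most $Knr_0^{7/4}M^{-3/2}\le Kn/M$. This proves \eqref{eq:length}.

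\step3 The flux along a segment. We have
\[
n(\Phi(T_*)-\Phi(T))=\sum_i\omega_i,\qquad\omega_i:=(T_*(X_i)-X_i)-(T_*(X_i)-X_{\sigma(i)}).
\]
The vector $\omega_i$ is a lift of $X_{\sigma(i)}-X_i$. It equals the vector $\xi_e$ of the tree edge if $\sigma(i)$ is the parent of $i$. In all cases $|\omega_i|\le2\rho_i+s_i$ by \eqref{eq:site}.

Call a moved vertex a stop if it is a jump or bad, and cut the cycles after each stop. In each resulting segment, all vertices except possibly the last are good. By (G3), a segment with $j$ vertices that ends at $i$ satisfies
\begin{equation}\label{eq:segment}
\Big|\sum_{\rm segment}\omega\Big|\le K\sqrt j+s_i+2\rho_i1_{\rho_i>\ell}.
\end{equation}
Summed over all segments, the last two terms give at most $n\eps+KnM^{-10}$, which is admissible in \eqref{eq:flux}. It remains to sum the terms $K\sqrt j$.

\step4 Runs. A stop is terminal if it is bad or lies in $A_M$. Any other stop $i$ is a good jump, and its segment has at most $Kr(i)$ vertices. We call such a stop a peak if the next stop $i^+$ on its cycle is not terminal and $r(i^+)\le r(i)$. Along a cycle, the classes of the stops increase strictly until a peak or a terminal stop is reached. So the segments are grouped into runs of at most $K$ segments, each of which ends at a peak or at a terminal stop.

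By Lemma \ref{lem:good}, by \eqref{eq:price}, and by \eqref{eq:c1} with $r=M$ and $s=M^{-1}$, there are at most $Kn(M^{-2}+M\eps)$ terminal stops. Their runs contain at most $nD$ vertices in total. By the Cauchy--Schwarz inequality, they produce the first term on the right of \eqref{eq:flux}.

A run that ends at a peak $i$ of class $r$ contributes at most $K\sqrt r$. Put $s:=\theta\sqrt rM^{-3/2}$, so that $M^{-2}\le s\le M^{-1}$ and $rs\le\theta$. We distinguish three cases.
\begin{itemize}
\item We have $s_i>s$ or $s_{i^+}>s$. By \eqref{eq:price}, there are at most $2n\eps/s$ such peaks.
\item We have $s_i\le s$ and $i^+=i$. Then the cycle is a single segment. Its sum $\sum\omega$ lies in $L\Z^d$ and has norm at most $K\sqrt M<L$ by \eqref{eq:segment}. So the sum vanishes, and we discard the cycle.
\item In the remaining case $i\in P_r(s)$, with exit $\sigma(i)$ and $i'=i^+$.
\end{itemize}
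By \eqref{eq:c2}, the peaks of class $r$ therefore contribute at most
\[
Kn\sqrt r\Big(\frac\eps s+\frac sr\theta^{\frac14}\Big)=Kn\big(\theta^{-1}M^{\frac32}\eps+\theta^{\frac54}M^{-\frac32}\big).
\]
Summing over $r$ proves \eqref{eq:flux}.
\end{proof}

\subsection{Shifting one of the point clouds}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:shift}]
Here $o(1)$ denotes a term that tends to zero in probability as $n\uparrow\infty$.

\step1 Concentration. Let $\Psi$ be the minimum of $\CC(T)+\CC(T')$ over a nonempty family of pairs of matchings that is specified in terms of the indices alone. Then $\sqrt\Psi$ is a Lipschitz function on $\T^{2n}$ with constant $\les n^{-1/2}$. The Poincar\'e inequality on $\T^{2n}$ gives
\begin{equation}\label{eq:conc}
{\rm Var}\sqrt\Psi\les\frac{L^2}n\to0.
\end{equation}
Since $|T_*(X_i)-X_i|\le\rho_i$, Lemma \ref{lem:cell} gives $\EE\CC(T_*)\les1$. Hence $\CC(T_*)=a_n+o(1)$ for a bounded deterministic sequence $a_n$.

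\step2 Cost and flux of $T_v$. Let $\CC_v$ and $\Phi_v$ be the cost and the mean displacement after the $Y_j$ have been shifted by $v$. The shift preserves the law of the points, so $\CC_v(T_v)=a_n+o(1)$ for every $v$. Expanding the square, we find for fixed $v'$
\[
a_n+o(1)\le\CC_{v+v'}(T_v)\le\CC_v(T_v)+v'\cdot\Phi_v(T_v)+\frac12|v'|^2.
\]
Small vectors $v'$ in the positive and negative coordinate directions show $\Phi_v(T_v)=o(1)$, in particular $\Phi(T_*)=o(1)$. The choice $v'=-v$ then bounds $\CC(T_v)$. By Lemma \ref{lem:cell}, with probability tending to one all displacements in the shifted problem are shorter than $\frac L4$, and then $\Phi(T_v)=\Phi_v(T_v)-v$. Altogether,
\begin{equation}\label{eq:tilt}
\eps(T_v)\le\frac12|v|^2+o(1),\qquad|\Phi(T_v)-\Phi(T_*)|=|v|+o(1).
\end{equation}

\step3 The shift changes many pairs. Let $\eta:=\ln^{-C_1}M$ and $\theta:=\eta^{8/9}$, with $C_1$ to be fixed. For small $v$, we choose a dyadic $M$ with $\frac13\eta M^{-3/2}\le|v|\le\eta M^{-3/2}$. By \eqref{eq:flux} and \eqref{eq:tilt}, for large $n$ we have with probability at least $\frac12$
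\[
\frac16\eta M^{-\frac32}\le K\frac{\sqrt{D(T_v,T_*)}}M+K\eta^{\frac{10}9}M^{-\frac32}.
\]
We fix $C_1$ so large that $K\eta^{1/9}\le\frac1{12}$. Then $D(T_v,T_*)\ge\eta^2/(KM)$, and thus
\begin{equation}\label{eq:half}
\P\Big(D(T_v,T_*)\ge|v|^{\frac23}\ln^{-C}\tfrac1{|v|}\ \mbox{ and }\ \eps(T_v)\le|v|^2\Big)\ge\frac12.
\end{equation}
This contains the lower bound in Theorem \ref{thm:shift}.

\step4 Conclusion. We apply \eqref{eq:half} with $|v|=\delta^{3/2}\ln^{C_2}\frac1\delta$, and \eqref{eq:length} with $M$ comparable to $\delta^{-1}\ln^{C_2}\frac1\delta$, where $C_2$ is large. For large $n$, each of the inequalities
\begin{equation}\label{eq:both}
\eps_n(2\delta)\le\delta^3\ln^C\tfrac1\delta,\qquad\eps_n(\tfrac\delta2)\ge\delta^3\ln^{-C}\tfrac1\delta
\end{equation}
then holds with probability at least $\frac12$. Let
\[
\Gamma(\delta):=\min\{\CC(T)+\CC(T')\,|\,D(T,T')\ge\delta\}-2\CC(T_*).
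\]
The choice $T'=T_*$ and the triangle inequality for $D$ give
\[
\eps_n(\tfrac\delta2)\le\Gamma(\delta)\le\eps_n(\delta)\le\Gamma(2\delta)\le\eps_n(2\delta).
\]
By \eqref{eq:conc} and the first inequality in \eqref{eq:both}, $\Gamma(\delta)$ and $\Gamma(2\delta)$ are within $o(1)$ of bounded deterministic sequences. So the bounds that they inherit from \eqref{eq:both} hold, up to a factor $2$, with probability tending to one. This proves Theorem \ref{thm:main}.

Finally, the lower bound in Theorem \ref{thm:main} and \eqref{eq:tilt} show that $D(T_v,T_*)\le|v|^{2/3}\ln^C\frac1{|v|}$ with probability tending to one. Since $D\le1$, the upper bound in Theorem \ref{thm:shift} follows.
\end{proof}

\end{document}
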